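\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem*{theoA}{Theorem A}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\N}{\mathcal N}
\newcommand{\CC}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\B}{\mathcal B}
\newcommand{\nn}{\mathbf n}
\newcommand{\al}{\alpha}
\newcommand{\ab}{\bar\alpha}
\newcommand{\w}{\omega}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Localization of the $\star$-ERRW]{The $\star$-Edge-Reinforced Random Walk is exponentially localized in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

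\begin{abstract}
We prove that the $\star$-Edge-Reinforced Random Walk of Bacallado, Sabot and Tarr\`es on a two-dimensional graph is a mixture of positive recurrent Markov chains with exponentially decaying invariant measure, however weak the reinforcement. This holds on every strongly connected $\Z^2$-periodic $\star$-directed graph. No reversibility is assumed, and the involution may have no fixed point. The result covers the $k$-dependent and the non-backtracking reinforced walks. It also shows that a walk in Dirichlet environment, even a ballistic one, localizes once it is glued to its time reversal along an arbitrarily sparse lattice. The only input on reinforced walks is the ``magic formula'' for the mixing measure on finite graphs.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Two-dimensional $\star$-directed graphs}
A $\star$-directed graph is a directed graph $\G=(V,E)$ with an involution $i\mapsto i^*$ of $V$ such that $e^*=(j^*,i^*)$ is an edge whenever $e=(i,j)$ is. We write $V_0$ for the set of fixed points. We let $V_1$ contain one vertex of each remaining pair $\{i,i^*\}$, and $\tilde E$ one edge of each pair $\{e,e^*\}$. A path $\gamma$ from $i$ to $j$ has a mirror image $\gamma^*$ from $j^*$ to $i^*$.

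A function $y$ on $E$ is \emph{symmetric} if $y_e=y_{e^*}$. We put $y_i=\sum_jy_{i,j}$ and $\dive(y)(i)=\sum_jy_{i,j}-\sum_jy_{j,i}$. A \emph{flow} is a positive symmetric function with zero divergence. It defines a Markov chain $\w_{i,j}=y_{i,j}/y_i$ with invariant measure $y_i=y_{i^*}$. This chain is Yaglom reversible: if $\w(\gamma)$ denotes the product of the $\w_e$ along a path $\gamma$ from $i$ to $j$, then
\begin{equation}\label{yaglom}
y_i\,\w(\gamma)=y_j\,\w(\gamma^*).
\end{equation}

We suppose that each vertex $i$ sits at a site $x_i\in\Z^2$, and that symmetric weights $(\al_e)$ are given. With $|\cdot|$ the supremum norm, we assume that for some integer $\ell$:
\begin{itemize}
\item[(H1)] each site carries between $1$ and $\ell$ vertices, $x_{i^*}=x_i$, and $|x_i-x_j|\le1$ for $(i,j)\in E$;
\item[(H2)] if $|x_i-x_j|\le1$, there is a directed path of length at most $\ell$ from $i$ to $j$;
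\item[(H3)] $1/\ell\le\al_e\le\ell$ for all $e$.
\end{itemize}
We write $B_r(x)=\{i:|x_i-x|\le r\}$.

Suppose for instance that $\G$ is strongly connected and that $\Z^2$ acts freely on it, commuting with $\star$, with finitely many orbits of vertices and edges. Then (H1) and (H2) hold: choose a $\star$-invariant fundamental domain and group its translates into large squares.

\subsection{The $\star$-Edge Reinforced Random Walk ($\star$-ERRW)}\label{s:def}
The $\star$-ERRW $(X_n)$ of \cite{BST} starts at a vertex $i_0$ with weights $\al$. At each step it follows an outgoing edge $e$, chosen with probability proportional to its current weight, and then adds one to the weight of $e$ and one to the weight of $e^*$. As in \cite{BST} we assume
\begin{equation}\label{div}
\dive(\al)=\delta_{i_0^*}-\delta_{i_0},
\end{equation}
which makes the walk partially exchangeable. We take $x_{i_0}=0$.

For each $i$, fix a shortest path $\tau_i$ from $i$ to $i^*$, and set $t_i=\frac12(\mathbf 1_{\tau_i}+\mathbf 1_{\tau_i^*})$. This function is symmetric and $\dive(t_i)=\delta_i-\delta_{i^*}$. Hence any divergence-free weights satisfy \eqref{div} after the local correction $t_{i_0^*}$ is added. The correction is zero if $i_0\in V_0$.

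When $\star$ is the identity we recover the Edge-Reinforced Random Walk (ERRW) of Coppersmith and Diaconis. Our subject is the non-reversible case, of which we give three periodic examples.

Firstly, in Bacallado's $k$-dependent walk \cite{Bac} on $\Z^2$, the vertices are the lattice paths with $k$ sites, the edges are the shifts, and $\star$ reverses a path.

Secondly, taking $k=2$ and forbidding U-turns gives the non-backtracking reinforced walk. There $\star$ fixes no vertex and no edge.

Thirdly, put translation invariant weights on the directed edges of $\Z^2$, and let $\star$ exchange this graph with a reversed copy. On the disjoint union, the $\star$-ERRW is the random walk in Dirichlet environment, which is ballistic when the drift is strong \cite{STo}. Identifying $i$ with $i^*$ for all $i\in m\Z^2$ gives a strongly connected graph, for any $m\ge2$.

\subsection{Recurrence and localization}
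The ERRW is exponentially localized for small weights in any dimension, by Sabot and Tarr\`es \cite{ST15} and by Angel, Crawford and Kozma \cite{ACK}. On $\Z^2$ and for arbitrary constant weights, Merkl and Rolles \cite{MR} obtained polynomial decay of the environment, and Sabot and Zeng \cite{SZ} deduced recurrence. Poudevigne \cite{Pou} extended recurrence to all recurrent networks by a monotonicity theorem.

Sabot and Tarr\`es \cite{ST} proposed to carry this program over to $\star$-directed graphs. The papers \cite{BST,ST} compute the mixing measures on finite graphs. Two obstacles stand between these formulas and the behavior on a lattice. The environment is subject to a divergence constraint, so its coordinates cannot be varied freely. Moreover, Rayleigh's monotonicity principle fails for non-reversible chains.

We show here that the two-dimensional $\star$-ERRW is localized for all weights. The general plan is to make a stiffness tend to zero by using logarithmically many scales, and then to apply a finite-size argument. It is borrowed from the recent proofs of exponential decay for planar $O(n)$ models \cite{OAI}; see also \cite{Li} and the account in \cite{Osh}. Lemma~\ref{estimator} is a Mermin--Wagner estimate in the spirit of \cite{MR}, and uses the log-convexity of the spanning tree polynomial as in \cite{DSZ}. The induction on scales is of the type introduced in \cite{FS}. Hermon \cite{Her} used short turnarounds, in a different way, to compare non-backtracking walks with reversible ones.

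The non-reversibility is handled by three tools: a coupling of the environments of walks with different starting points (Proposition~\ref{loops}~(iv)), a reflection inequality for Yaglom reversible chains (Lemma~\ref{reflection}), and a family of linear vector fields preserving the divergence constraint (Section~\ref{s:est}).

\section{Statement of the results}
Throughout, $c$ and $C$ are positive constants that depend only on $\ell$ and may change from line to line.

\subsection{Exponential localization}
\begin{theorem}\label{main}
Assume (H1)--(H3) and \eqref{div}. There is a random flow $y$ on $\G$, with $y_{i_0}=1$, such that the $\star$-ERRW is the mixture of the Markov chains $\w_{i,j}=y_{i,j}/y_i$, and for all $n\ge1$
$$
\P\left(y_i>e^{-c|x_i|}\text{ for some $i$ with }|x_i|\ge n\right)\le Ce^{-n^c}.
$$
\end{theorem}

\begin{corollary}\label{cor}
The $\star$-ERRW is a mixture of positive recurrent Markov chains, and a.s. $\limsup_n|x_{X_n}|/\log n\le C$.
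\end{corollary}

\begin{remark}
Since $\ell$ is arbitrary, there is no restriction on the size of the weights. In particular the three examples of Section~\ref{s:def} are localized for all values of their parameters. We do not estimate the dependence of $c$ on the weights.
\end{remark}

\begin{remark}
It is essential that $i$ can be joined to $i^*$. Without the identifications in the third example, the environment is i.i.d. It is then a.s. not positive recurrent, since an invariant probability would be a positive, stationary and summable random field on $\Z^2$.
\end{remark}

\subsection{The mixing measure and the weights of closed paths}\label{s:loops}
After subdividing the edges (Appendix~\ref{s:sub}), we may assume that there are no loops and that $e\ne e^*$ for all $e$.

\begin{theoA}[{\cite[Theorem 1]{BST}}]
Consider a finite strongly connected $\star$-directed graph of this kind, with positive symmetric weights satisfying \eqref{div}. Put $\kappa_i=\min(\al_i,\al_{i^*})$ for $i\notin V_0$, and $\kappa_i=\frac12(\al_i+1-\delta_{i_0}(i))$ for $i\in V_0$. The $\star$-ERRW is the mixture of the chains $\w$, where the flow $y$, normalized by $\sum_{\tilde E}y_e=1$, has Lebesgue density
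\begin{equation}\label{magic}
A\,\frac{\prod_{V_0}2^{\kappa_i}\prod_{V_0\cup V_1}\Gamma(\kappa_i)}{\prod_{\tilde E}\Gamma(\al_e)}\;
\frac{\sqrt{y_{i_0}}\,\prod_{\tilde E}y_e^{\al_e-1}}{\prod_{V}y_i^{\al_i/2}\prod_{V_0}\sqrt{y_i}}\,\sqrt{D(y)}.
\end{equation}
Here $A$ depends only on the graph, and $D(y)=\sum_T\prod_{e\in T}y_e$ is a sum over the spanning trees directed towards a fixed vertex.
\end{theoA}

Let $\ab=\al+t_{i_0}$, which is divergence-free on $\G$. For each site $x$, use (H2) to choose a closed path $\CC_x$ that traverses every edge with an endpoint in $B_{\ell+1}(x)$. Its length is at most a constant $L=L(\ell)\ge2\ell+1$. Put
$$R_x=1/\w(\CC_x).$$
A self-avoiding path made of edges of $\CC_x$ has weight at least $1/R_x$. Also $y_e\ge y_i/R_x$ for every edge $e$ and every vertex $i$ of $\CC_x$.

A \emph{network} is a finite graph obtained from $(\G,\ab)$ by contracting some disjoint $\star$-invariant sets, each to a fixed point of $\star$ called a \emph{pole}. Loops are erased, and parallel edges are merged by adding their weights. The other vertices are called \emph{free}. A network is strongly connected and its weights are divergence-free.

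For a pole $a$, let $\P_a$ be the law \eqref{magic} with starting point $a$ and weights $\ab$. If $B_L(x_i)$ is free, let $\P_i$ be the law with starting point $i$ and weights $\ab+t_{i^*}$.

Under each of these laws we attach to every pole $p$ an independent variable $\xi_p$ of law Gamma$(\kappa_p)$. An excursion $\gamma$ from $p$ receives the \emph{mass} $\nn_p(\gamma)=\xi_p\,\w(\gamma)$. For a $\star$-invariant set $S\not\ni p$ we put
$$
M_p(S)=\nn_p(\text{excursions that hit }S)=\xi_p\Big(1-\sum_{\gamma\cap S=\emptyset}\w(\gamma)\Big).
$$
This quantity is increasing and subadditive in $S$.

\begin{proposition}\label{loops}
Let $a$ and $p$ be poles, and let $S$ be $\star$-invariant.

{\bf(i)} Under any law \eqref{magic}, the joint law of the weights $\w(\gamma)$ of the closed paths in $S$ depends only on the initial weights of the edges inside $S$ and on $(\kappa_j)_{j\in S}$. Disjoint sets $S$ give independent families. The joint law of the masses of the excursions from $p$ in $S$ does not depend on $\kappa_p$. If $\gamma$ is a closed path of bounded length through free vertices, then $\E[\w(\gamma)^{-c}]\le C$. The same bound holds for the mass of an excursion of bounded length with free interior vertices.

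{\bf(ii)} Let $p\notin S$. If $a\in S$, then $\P_a(M_p(S)\le m)\le2\sqrt m$ for all $m>0$. The same holds under $\P_i$ if $B_L(x_i)\subseteq S$.

{\bf(iii)} Normalize the flow by $y_a=\xi_a$. Then
$$
\frac{d\P_i}{d\P_a}=\psi_i:=c_i\sqrt{y_i\,\w(\tau_{i^*})},\qquad c\le c_i\le C.
$$

{\bf(iv)} Under each of $\P_a$ and $\P_i$ one can define symmetric random factors $b_e\in(0,1]$, independent of $(\w,\xi_a)$, such that the family $\big(\nn_a(\gamma)\,b(\gamma)\big)_\gamma$ has the same law in both cases. Here $b(\gamma)$ is the product of the $b_e$ along $\gamma$. We have $b_e=1$ unless $e$ has an endpoint in $B_\ell(x_i)$, and $b(\CC_{x_i})\ge c$ with probability at least $c$.
\end{proposition}

Parts (i) and (ii) are analogues of known properties of the random potential of the Vertex Reinforced Jump Process \cite{STZ}.

\section{Proof of the results of Section~\ref{s:loops}}
Let $\gamma_1,\dots,\gamma_k$ be closed paths, and let $s_1,\dots,s_k$ be real numbers close to $0$. Counting $\gamma_l$ with multiplicity $s_l$, let $n_e$ be the number of crossings of $\{e,e^*\}$ and $m_j$ the number of visits to $\{j,j^*\}$. Then $n$ is symmetric and divergence-free. Multiplying \eqref{magic} by $\prod_l\w(\gamma_l)^{s_l}$ gives, up to normalization, the density with weights $\al+n$, for which $\kappa_j$ becomes $\kappa_j+m_j$. With $(u)_s=\Gamma(u+s)/\Gamma(u)$, it follows that
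\begin{equation}\label{mellin}
\E\Big[\prod_l\w(\gamma_l)^{s_l}\Big]=\frac{\prod_{\tilde E}(\al_e)_{n_e}}{\prod_{V_0}2^{m_j}\prod_{V_0\cup V_1}(\kappa_j)_{m_j}}.
\end{equation}
These moments determine the joint law. Passing from weights to masses cancels the factor $(\kappa_p)_{m_p}$. All the assertions of (i) can be read off from this formula.

(ii) A variable of law Beta$(u,u'-u)$ has moments $(u)_s/(u')_s$. Apply \eqref{mellin} to the excursions from $p$ avoiding $S$. The only difference between the given law and $\P_p$ is that $\kappa_p$ equals $(\ab_p+1)/2$ instead of $\ab_p/2$. So the weights of these excursions are distributed as under $\P_p$, all multiplied by one independent variable $\beta$ of law Beta$(\ab_p/2,1/2)$. Hence $M_p(S)$ stochastically dominates $\xi_p(1-\beta)$, which has law Gamma$(1/2)$.

(iii) Adding $t_j$ to the weights multiplies the $y$-dependent part of \eqref{magic} by $\sqrt{\w(\tau_j)}$. Moving the starting point from $a$ to $i$ multiplies it by $\sqrt{y_i/y_a}$. The density of $\xi_a$ is multiplied by $\sqrt{\xi_a}\,\Gamma(\ab_a/2)/\Gamma((\ab_a+1)/2)$, and this ratio of Gamma functions cancels the change of $\Gamma(\kappa_a)$ in \eqref{magic}. Only boundedly many other constant factors change, each by a bounded ratio.

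(iv) Compare the moments of the masses under the two laws. They differ only in the parameters of edges and vertices of $\tau_{i^*}$ and its mirror image. Under $\P_i$, give each pair $\{e,e^*\}$ with $t_{i^*}(e)>0$ an independent factor of law Beta$(\ab_e,t_{i^*}(e))$. This turns its parameter into $\ab_e$.

Suppose next that a pair $\{j,j^*\}$ of free vertices has parameters $\kappa<\kappa'$ under the two laws. Under the law with parameter $\kappa$, take an independent $\beta$ of law Beta$(\kappa,\kappa'-\kappa)$, and give each edge a factor $\sqrt\beta$ for each of its endpoints in $\{j,j^*\}$. This turns $\kappa$ into $\kappa'$. The moments now agree. There are boundedly many Beta variables, with first parameter at least $c$ and second at most $C$, which gives the last assertion.\qed

\section{Proof of Theorem~\ref{main}}
Fix $s=1/24$ and define
$$
g(r)=\sup\E_a\big[M_a(B_r(x))\big],\qquad q(r)=\sup\E_a\big[M_a(B_r(x))^s\big].
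$$
The suprema run over all sites $x$, all networks in which $B_{10r}(x)$ is free, and all poles $a$. The next two propositions are proved in Sections~\ref{s:g} and~\ref{s:q} respectively.

\begin{proposition}\label{pg}
For large $r$ we have $g(r)\le C/\log r$.
\end{proposition}

\begin{proposition}\label{pq}
There are $\theta\in(0,1)$ and an integer $r_0$ such that $q(r_k)\le C\exp(-cr_k^\theta)$, where $r_k=20^kr_0$.
\end{proposition}

We first turn Proposition~\ref{pq} into a local event. For a vertex $i$, let $p(i,j)$ be the probability that the chain started at $i$ first leaves $B_{10r}(x_i)$ at $j$. Let $p^*(i,j)$ be the total weight of the mirror images of the corresponding paths. By \eqref{yaglom}, $y_ip(i,j)=y_jp^*(i,j)$, so that $\sqrt{y_i}=\sum_j\sqrt{p(i,j)p^*(i,j)\,y_j}$. Put
$$
\Theta_r(i)=\sum_j\Big(R_{x_i}R_{x_j}\;p(i,j)\,\w(\tau_j)\,p^*(i,j)\,\w(\tau_{i^*})\Big)^{1/2}.
$$
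The product of the last four factors is a sum of weights of closed paths running through $i,j,j^*,i^*$. Thus for $r>L$ the variable $\Theta_r(i)$ is a function of the weights of the closed paths in $B_{11r}(x_i)$. Since $R_{x_j}\w(\tau_j)\ge1$,
\begin{equation}\label{climb}
\sqrt{y_i}\le\Theta_r(i)\,\max\{\sqrt{y_j}:|x_j-x_i|=10r+1\}.
\end{equation}
We say that $i$ is \emph{$k$-bad} if $\Theta_{r_k}(i)>1/2$.

\begin{lemma}\label{bad}
Suppose that $B_{12r_k}(x_i)$ is free, carries the weights $\ab$, and does not contain the starting point. Then $i$ is $k$-bad with probability at most $C\exp(-cr_k^\theta)$.
\end{lemma}
\begin{proof}
Let $r=r_k$ be large, and let $u$ be the bound of Proposition~\ref{pq}. By Proposition~\ref{loops}~(i) we may work under $\P_a$, where the only pole $a$ is the complement of $B_{10r+L+1}(x_i)$. Normalize by $y_a=\xi_a$, and write $M=M_a(B_r(x_i))$. By Proposition~\ref{loops}~(ii) and (iii),
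$$
\P_a(\psi_i>u^{1/4})\le\P_a(M>u)+u^{-1/4}\P_i(M\le u)\le u^{1-s}+2u^{1/4}.
$$
Each exit point $j$ lies on an excursion $\gamma$ of bounded length, and $y_j\ge\nn_a(\gamma)$. So, outside an event of probability $Cru^c$, we have $\psi_i\le u^{1/4}$, and the numbers $R_{x_i}$, $R_{x_j}$, $1/y_j$ are all at most $u^{-1/20}$. Since $pp^*\le y_i/y_j$ and $y_i\le C\psi_i^2R_{x_i}$, we then get $\Theta_r(i)\le Cru^{3/20}\le1/2$.
\end{proof}

Contract the complement of $B_N(0)$ to a pole, and let $\P^N$ be the law \eqref{magic} for the original weights $\al$ and the starting point $i_0$. Fix $i$ with $|x_i|=n$ large, and let $N\ge3n$. We claim that
\begin{equation}\label{goal}
\P^N(y_i>e^{-cn}y_{i_0})\le Ce^{-n^c}.
\end{equation}

Let $k_0$ be a large constant, and let $k_1$ be the largest $k$ with $r_k\le\sqrt n$. By Lemma~\ref{bad} we may assume that no vertex of $B_{n/4}(x_i)$ is $k_1$-bad. The \emph{level} of such a vertex is the least $k\ge k_0$ for which it is not $k$-bad. By \eqref{climb}, from a vertex of level $k$ we can step to a vertex at distance $10r_k+1$ where $y$ is at least four times larger. Starting from $i$, we repeat this until we leave $B_{n/4}(x_i)$. This must happen, because $y$ increases strictly.

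Let us show that at least $cn$ steps are needed. For each $k$, tile $\Z^2$ with squares of side $r_k$, called $k$-squares. We extract a subsequence of our vertices as follows. From a vertex of level $k$, go to the successor of the last vertex of the sequence that has level $k$ and lies in the same $k$-square. This move has length at most $12r_k$, and no $k$-square is used twice at level $k$. Keep the first moves, until the sum of their $r_k$ reaches $n/48$. They form a polygonal line of length at most $n/2$. For each $k\le k_1$, this line meets a connected set of at most $Cn/r_k$ $k$-squares, including that of $x_i$.

A move of level $k>k_0$ starts in a $k$-square that carries a $(k-1)$-bad vertex. By Proposition~\ref{loops}~(i) and Lemma~\ref{bad}, these events have probability at most $\exp(-cr_k^\theta)$, and their range of dependence is bounded on the grid of $k$-squares. By Lemma~\ref{peierls}, the probability that some connected set as above contains $nr_k^{-1-\theta/2}$ such squares is at most
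$$
C^{n/r_k}\exp\big(-cnr_k^{-1+\theta/2}\big)\le e^{-\sqrt n},
$$
provided that $k_0$ is large. Outside these events, the levels $k>k_0$ contribute at most $n\sum_{k>k_0}r_k^{-\theta/2}\le n/96$ to the sum. So there are at least $n/(96r_{k_0})$ moves. Hence $y_i\le4^{-c_1n}y_j$ for some $j\in B_{n/2}(x_i)$, where $c_1=1/(96r_{k_0})$.

As in the proof of Proposition~\ref{loops}~(iii), the density of $\P_j$ with respect to $\P^N$ is comparable to $(y_j\w(\tau_{j^*})\w(\tau_{i_0})/y_{i_0})^{1/2}$. Therefore
$$\E^N\big[(y_j/(y_{i_0}R_0R_{x_j}))^{1/2}\big]\le C.$$
Together with $\E^N[R_x^c]\le C$, this gives $\P^N(y_j>2^{c_1n}y_{i_0})\le Ce^{-cn}$. Summing over $j$ proves \eqref{goal}.

The bound on the $R_x$ also shows that each $\log(y_e/y_{i_0})$ is tight as $N\to\infty$. Let $y$ be a subsequential limit in law of the flows normalized by $y_{i_0}=1$. It is a flow on $\G$. It represents the $\star$-ERRW, because the probability of a fixed finite path does not depend on $N$ for large $N$. The bound \eqref{goal} passes to the limit, and summing over $i$ proves the theorem.\qed

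\begin{proof}[Proof of Corollary~\ref{cor}]
Almost surely $y_i\le e^{-c|x_i|}$ for all but finitely many $i$, so the invariant measure is finite. By invariance, $\P(X_n=i\mid y)\le y_i$. Hence $\sum_n\P(|x_{X_n}|>C\log n\mid y)<\infty$ a.s.
\end{proof}

\section{Proof of Proposition~\ref{pq}}\label{s:q}
In this section we assume Proposition~\ref{pg}.

We begin with an identity. Let $y$ be a flow on a finite graph, and let $a,b\in V_0$. Let $h(i)$ be the probability of hitting $b$ before $a$ from $i$, and let $J=\sum_jy_{a,j}h(j)$. By \eqref{yaglom}, $J=\sum_jy_{b,j}(1-h(j))$ as well. Since $\dive(y)=0$ and $h$ is harmonic off $\{a,b\}$,
\begin{equation}\label{energy}
\sum_{(i,j)}y_{i,j}(h(j)-h(i))^2=2\sum_ih(i)\sum_jy_{i,j}(h(i)-h(j))=2J.
\end{equation}

The next lemma says that excursions cannot cross a region with turnarounds unless some of them are reflected. It is deterministic.

\begin{lemma}[Reflection inequality]\label{reflection}
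Let $a,b$ be poles, and let $O$ be a $\star$-invariant set of other vertices that meets every path from $a$ to $b$. Suppose that for each $z\in O$ there is a closed path through $z$ and $z^*$, avoiding $a$ and $b$, of weight at least $1/K$. Let $N_a$ be the mass of the excursions from $a$ that hit $O$ and avoid $b$, and define $N_b$ symmetrically. Then
$$M_a(b)\,M_b(a)\le4K^2N_aN_b.$$
\end{lemma}
\begin{proof}
By homogeneity we may replace $\xi_a,\xi_b$ by $y_a,y_b$. The claim is then $J^2\le4K^2N_aN_b$.

The chain observed on $\{a,b\}\cup O$ is given by a nonnegative flow $\tilde y$ with the same $h$ and the same $J$. For $z\in O$, put $\mu_a(z)=\tilde y_{a,z}=\tilde y_{z^*,a}$. Then $\sum\mu_ah=J$ and $\sum\mu_a(1-h)=N_a$. The hypothesis gives $1-h(z^*)\le K(1-h(z))$. Using $h^2\ge1-2(1-h)$, we see that the edges between $a$ and $O$ contribute to \eqref{energy}, written for $\tilde y$, the amount
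$$
\sum_z\mu_a(z)\big(h(z)^2+h(z^*)^2\big)\ge2(J+N_a)-2(1+K)N_a=2J-2KN_a.
$$
Similarly, the edges between $b$ and $O$ contribute at least $2J-2KN_b$. The total is at most $2J$, so $J\le K(N_a+N_b)$.

For $\lambda>0$, let $k=\lambda(1-h)+\lambda^{-1}h$. Then $k(i^*)y_{i,j}k(j)$ is again a flow, because $k$ is harmonic off $\{a,b\}\subseteq V_0$. It gives the same weight to the closed paths avoiding $a$ and $b$. It replaces $(J,N_a,N_b)$ by $(J,\lambda^2N_a,\lambda^{-2}N_b)$. Optimizing over $\lambda$ gives $J\le2K\sqrt{N_aN_b}$.
\end{proof}

We apply the lemma with $O$ the set of vertices $z$ of an annulus such that $R_{x_z}\le K$. By Proposition~\ref{loops}~(i) and Lemma~\ref{peierls}, we can fix the constant $K$ so that the following holds. In each annulus of width $r$ used below, this set meets every crossing path, outside an event of probability $Ce^{-cr}$.

Let $r=20\rho$ with $\rho$ large, and let $t\ge1$. Write $B_r=B_r(x)$, and let $\N$ be a network with a pole $a$ in which $B_{10r}$ is free. Let $\N'$ be obtained from $\N$ by contracting $B_r$ to a pole $b$. Let $\N''$ be the network whose only poles are $b$ and $a'=V\setminus B_{4r}$.

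Each of the spheres of radius $2r$, $3r$ and $6r$ around $x$ can be covered by $C$ boxes $B_\rho(x')$ centered on it. In each use below the boxes $B_{10\rho}(x')$ are free, so subadditivity gives bounds in terms of $g(\rho)$ or $q(\rho)$. In $\N'$, define
\begin{align*}
Y&=\nn_b(\text{excursions that leave $B_{4r}$ and avoid $a$}),\\
Z&=\nn_b(\text{excursions that leave $B_{2r}$ and stay in $B_{4r}$}).
\end{align*}
We write $\delta$ for any quantity bounded by $C(t^{-1/2}+e^{-cr})$.

\emph{Step 1: in $\N'$ we have $\P_a(Y>4K^2t^2Z)\le\delta$.}
The pair $(Y,Z)$ is a function of the masses of the excursions from $b$ avoiding $a$. By Proposition~\ref{loops}~(i), we may therefore replace $\P_a$ by $\P_b$. Now $Y\le M_b(V\setminus B_{4r})$, and the pair $(M_b(V\setminus B_{4r}),Z)$ has the law of $(M_b(a'),Z)$ under $\P_b$ in $\N''$.

In $\N''$, apply Lemma~\ref{reflection} in the annulus $B_{3r}\setminus B_{2r}$. Outside an event of probability $Ce^{-cr}$, it gives
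$$M_b(a')\,M_{a'}(b)\le4K^2ZZ',$$
where $Z'$ is the mass of the excursions from $a'$ that hit $B_{3r}$ and avoid $b$. By Proposition~\ref{loops}~(i), $\E_b[Z']=\E_{a'}[Z']\le Cg(\rho)\le C$. By (ii), $\P_b(M_{a'}(b)\le1/t)\le2t^{-1/2}$. These bounds prove Step 1.

\emph{Step 2: the recursion.}
In $\N'$, apply Lemma~\ref{reflection} in the annulus $B_{6r}\setminus B_{5r}$. Outside an event of probability $Ce^{-cr}$, it gives $M_a(b)M_b(a)\le4K^2M_a(B_{6r})\,Y$. By Step 1 and Proposition~\ref{loops}~(ii),
$$
\P_a\big(M_a(b)>Ct^3Z\,M_a(B_{6r})\big)\le\delta.
$$
The variables $Z$ and $M_a(B_{6r})$ are independent. Indeed, the first depends on $\xi_b$ and on closed paths in $B_{4r}$, and the second on $\xi_a$ and on closed paths outside $B_{6r}$. We have $\E_a[Z^s]=\E_b[Z^s]\le Cq(\rho)$.

Moreover, $M_a(b)$ and $M_a(B_{6r})$ have the same laws as $M_a(B_r)$ and $M_a(B_{6r})$ in $\N$. Hence $\E_a[M_a(b)]\le C$ and $\E_a[M_a(B_{6r})^s]\le Cq(\rho)$. Using H\"older's inequality on the exceptional event, we obtain
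$$
q(20\rho)\le Ct^{3s}q(\rho)^2+C\big(t^{-1/2}+e^{-2c_2\rho}\big)^{1-s}
$$
for some constant $c_2>0$.

Put $u(\rho)=q(\rho)+e^{-c_2\rho}$. It tends to $0$, because $q\le g^s$. Choosing $t=u(\rho)^{-4}$ gives $u(20\rho)\le C_1u(\rho)^{3/2}$. If $r_0$ is so large that $C_1^2u(r_0)\le e^{-1}$, then $C_1^2u(r_k)\le\exp(-(3/2)^k)$. This proves the proposition with $\theta=\log(3/2)/\log20$.\qed

\section{Vanishing of the flux: Proof of Proposition~\ref{pg}}\label{s:g}
We translate the sites so that $x=0$, and take $r$ large. Contract $B_r(0)$ to a vertex $b$, and then merge $a$ and $b$ into a single pole $\partial$. We write $\P=\P_\partial$ and normalize by $y_\partial=\xi_\partial$. No vertex is adjacent to both $a$ and $b$. So $y$ is also a flow on the graph in which $a$ and $b$ are kept distinct, and we define $h$ and $J$ as in \eqref{energy}.

The quantity $\E_a[M_a(B_r(0))]$ that we must bound is equal to $\E[J]$. Indeed, both are sums over the paths from $a$ to $b$ with no intermediate visit to either. In both, a path contributes half the initial weight of its first edge, times the probability that the $\star$-ERRW then makes the remaining steps. Considering the first steps of the first two excursions, we also find
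\begin{equation}\label{second}
\E[J^2]\le\E[y_b^2]\le\E[\xi_\partial^2]\,\frac{\ab_b(\ab_b+2)}{\ab_\partial(\ab_\partial+2)}=\frac{\ab_b(\ab_b+2)}4\le Cr^2.
\end{equation}

By \eqref{yaglom}, the excursions from $a$ to $b$ put mass $y_{i,j}(1-h(i^*))h(j)$ on the edge $(i,j)$. Let $U$ be any $\star$-invariant function with $U(a)=0$ and $U(b)=1$. Summing its increments along these excursions, and pairing $e$ with $e^*$, we get
\begin{equation}\label{flux}
J=\frac12\sum_{(i,j)}y_{i,j}\big(h(j)-h(i^*)\big)\big(U(j)-U(i)\big).
\end{equation}
We shall evaluate the term $(i,j)$ under $\P_i$. The function $U$ will depend on $y$ in such a way that, for every $i$, it is almost flat near $i$ under $\P_i$.

\subsection{Moving the starting point}
For $2r<|x_i|\le9r$, put $S=B_{\ell+1}(x_i)$, $R=R_{x_i}$, and
$$\D_i=y_i\,(\osc_Sh)^2.$$
Following $\CC_{x_i}$, we see that $\D_i/R\le C\sum_{(j,j')\in\CC_{x_i}}y_{j,j'}(h(j')-h(j))^2$. So by \eqref{energy},
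\begin{equation}\label{sumD}
\sum_i\D_i/R_{x_i}\le CJ.
\end{equation}

\begin{lemma}\label{move}
We have $\E_i[\D_iR^{-15}]\le C\,\E[\D_iR^{-1}]$.
\end{lemma}
\begin{proof}
Take the factors $b_e$ of Proposition~\ref{loops}~(iv) for the pole $\partial$. Let $k(j)$ be the mean of $b(\gamma)$, where $\gamma$ is the trajectory of the chain from $j$ until it hits $\partial$; thus $k(\partial)=1$. Then $y'_{j,j'}=k(j^*)y_{j,j'}b_{j,j'}k(j')$ is a flow. Its transition probabilities at $j\ne\partial$ are
\begin{equation}\label{doob}
\w'_{j,j'}=\w_{j,j'}\,b_{j,j'}\,k(j')/k(j).
\end{equation}
Its excursion masses are $\nn_\partial(\gamma)b(\gamma)$. These masses determine $y'$, so $y'$ has the same law under $\P$ and $\P_i$.

Define $h'$, $\D_i'$ and $R'$ from $y'$. Then $R'=R/b(\CC_{x_i})\ge R$, and $b_e\ge1/R'$ for all $e$. We claim that
\begin{equation}\label{stable}
\D_i'\le CR'^{\,7}\D_i\qquad\text{and}\qquad\D_i\le CR'^{\,7}\D_i'.
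\end{equation}

Any two points of $S$ are joined by a self-avoiding path made of edges of $\CC_{x_i}$. By \eqref{doob}, the ratios of $k$ on $S$ are therefore at most $R'$. Let $G'$ be the Green function of $\w'$ killed at $\partial$. For distinct $j,j'\in S$,
$$
0\le G'(j,j)-G'(j',j)=\frac{P'_{j'}(\text{no visit to }j)}{P'_j(\text{no return to }j)}\le R',
$$
because the chain from $j$ may first follow such a path to $j'$.

Put $\phi=h-h(i)$ and $\eta(j)=\sum_{j'}\w_{j,j'}(b_{j,j'}-1)\phi(j')$. The function $\eta$ is supported in $S$, and $|\eta|\le R'\osc_Sh$. By \eqref{doob}, $\w'(\phi/k)=(\phi+\eta)/k$ off $\partial$. Comparing the values at $a$ and $b$, we deduce that
$$h'-h(i)=\phi/k+G'(\eta/k).$$
Hence $\osc_Sh'\le CR'^{\,3}(\osc_Sh)/k(i)$. Also $y'_i=k(i)k(i^*)y_i\le R'k(i)^2y_i$. This proves the first inequality in \eqref{stable}. The second follows by exchanging the two chains and replacing $b_e$, $k$ by $1/b_e$, $1/k$; all the bounds used remain valid.

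Using the independence of the factors, then \eqref{stable} and the equality in law, we conclude that
\begin{align*}
c\,\E_i[\D_iR^{-15}]\le\E_i[\D_iR'^{\,-15}]&\le C\,\E_i[\D_i'R'^{\,-8}]\\
&=C\,\E[\D_i'R'^{\,-8}]\le C\,\E[\D_iR^{-1}].\qedhere
\end{align*}
\end{proof}

\subsection{Estimating the starting point from the environment}\label{s:est}
The variables $R_x$ may have heavy tails, so we introduce auxiliary marks $\sigma$. Given $y$, each site with $2r<|x|\le9r$ is independently marked \emph{good} with probability $e^{-\varepsilon R_x}$, and \emph{bad} otherwise. We use the same rule under $\P$ and under every $\P_i$, so that $\psi_i$ remains the density of $\P_i$ with respect to $\P$.

Let $\B$ be the set of sites within distance $5L$ of a bad site. By Proposition~\ref{loops}~(i) and Lemma~\ref{peierls}, we can fix $\varepsilon>0$ so that the diameters of the components of $\B$ have exponential tails, uniformly under all these laws. All the moments of $R_x\mathbf 1_{\{x\text{ good}\}}$ are bounded.

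Given $\sigma$, call $f:\Z^2\to\R$ \emph{admissible} if it vanishes outside $\{3r<|x|\le8r\}$ and is constant on each component of $\B$. We write $f_j=f(x_j)$, with $f=0$ at the poles. Let $\Delta_x$ be the oscillation of $f$, and $\bar R_x$ the maximum of the $R_{x'}$, over the sites $x'$ within distance $2L$ of $x$. If $\Delta_x\ne0$, all these sites are good.

\begin{lemma}\label{estimator}
For each $\sigma$ there is a linear map $f\mapsto\Phi(f)$, from admissible functions to functions of $y$, with the following property. For every $i$ with $2r<|x_i|\le9r$ and $\Delta_{x_i}=0$,
$$
\E_i\big[(\Phi(f)-f_i)^2\mid\sigma\big]\le C\sum_x\Delta_x^2\,\E_i\big[\bar R_x^3\mid\sigma\big].
$$
\end{lemma}
\begin{proof}
The function \eqref{magic} is homogeneous of degree $|V_1|-|\tilde E|$, which is minus the dimension of the cone of flows. So under $\P(\cdot\mid\sigma)$, the flow normalized by $y_\partial=\xi_\partial$ has a Lebesgue density $p$ on this cone, and up to an additive constant
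\begin{align*}
\log p={}&-y_\partial+\sum_{\tilde E}(\ab_e-1)\log y_e-\sum_{j\ne\partial}\frac{\ab_j+\mathbf 1_{V_0}(j)}2\log y_j+\frac12\log D\\
&-\varepsilon\sum_{x\text{ good}}R_x+\sum_{x\text{ bad}}\log(1-e^{-\varepsilon R_x}).
\end{align*}

The symmetric function $y_{j,j'}(f_j+f_{j'})$ has divergence
$$d_j=\sum_{j'}(y_{j,j'}-y_{j',j})(f_{j'}-f_j),$$
where $y=0$ off $E$. We have $d_{j^*}=-d_j$, so $\frac12\sum_ld_lt_l$ has the same divergence. Therefore
$$
y\longmapsto\Big(y_{j,j'}(f_j+f_{j'})-\frac12\sum_ld_l\,t_l(j,j')\Big)_{(j,j')}=:(y_eF_e)_e
$$
is a linear map from the space of symmetric divergence-free functions to itself. It also depends linearly on $f$. We regard it as a vector field $X$, acting on functions by differentiation. Its divergence as a vector field is the constant $\tr X$. We define
$$\Phi(f)=-\tr X-X\log p.$$

Each $F_e$, for $e=(j,j')$, is $f_j+f_{j'}$ plus boundedly many terms of the form $\lambda(f_{l'}-f_l)\,y_{e'}/y_e$. Here $|\lambda|\le1$, $t_l(e)>0$, and $e'$ joins $l$ and $l'$, so that $y_{e'}/y_e\le R_{x_l}$. Also $X(y_{e'}/y_e)=(F_{e'}-F_e)\,y_{e'}/y_e$. Hence, for the edges with an endpoint in $B_L(x)$,
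\begin{equation}\label{F}
|F_e-2f(x)|\le C\bar R_x\Delta_x,\qquad|XF_e|\le C\bar R_x^2\Delta_x^2.
\end{equation}
Near the poles, $F_e=0$. Next, we have
\begin{align*}
X^2\log y_e&=XF_e,\\
X^2\log y_j&=\langle XF_e\rangle_j+\operatorname{Var}_j(F_e),\\
X^2\log D&=\Big\langle\sum_{e\in T}XF_e\Big\rangle+\operatorname{Var}\Big(\sum_{e\in T}F_e\Big)\ge-\sum_e|XF_e|.
\end{align*}
In the second line, $e$ is an edge out of $j$ chosen according to $\w$. In the third, $T$ is chosen with probability proportional to $\prod_Ty_e$.

Since $\log R_x$ is the sum of $\log y_j-\log y_{j,j'}$ along $\CC_x$, we also get $|X\log R_x|\le C\bar R_x\Delta_x$ and $|X^2R_x|\le C\bar R_x^3\Delta_x^2$. In particular $XR_x$ vanishes identically at the bad sites. Altogether,
\begin{equation}\label{hess}
-X^2\log p\le C\sum_x\bar R_x^3\Delta_x^2.
\end{equation}

The function $\psi_i$ is homogeneous of degree $1/2$ in the $y_e$ near $i$. If $\Delta_{x_i}=0$, then $F_e=2f_i$ on these edges, and so $X\log\psi_i=f_i$. Thus
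$$\Sigma:=f_i-\Phi(f)=\tr X+X\log(\psi_ip).$$
As $\psi_ip$ is proportional to the density of $\P_i(\cdot\mid\sigma)$, integration by parts gives
$$\E_i\big[\zeta(\Sigma^2+X\Sigma)+\Sigma\,X\zeta\mid\sigma\big]=0$$
for every smooth $\zeta$ with compact support in the cone.

Take $\zeta=\prod_e\zeta_0(n^{-1}\log y_e)$, where $\zeta_0$ is a smooth cutoff equal to $1$ near $0$. Then $|X\zeta|\le Cn^{-1}\sum_e|F_e|$. The functions $F_e$, $\Sigma$ and $X\Sigma$ are bounded by polynomials in the $R_x$ at good sites, so we may let $n\to\infty$. We obtain $\E_i[\Sigma^2\mid\sigma]=\E_i[-X^2\log p\mid\sigma]$, and \eqref{hess} concludes the proof.
\end{proof}

\subsection{The test function}
Let $\pi$ send each site of $\B$ to the lexicographically first site of its component, and fix all other sites. Put $\varrho_x=\max\{|\pi x'-x|:|x'-x|\le2L\}$ and $\Omega=\{\varrho_x\le r^{1/5}\text{ for all }x\}$. These depend only on $\sigma$. The $\varrho_x$ have bounded moments under every $\P_i$, and $\P(\Omega^c)\le C\exp(-cr^{1/5})$. By \eqref{second},
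\begin{equation}\label{Oc}
\E[J;\Omega^c]\le C/r.
\end{equation}

Let $v$ be smooth on $\R^2$, equal to $1$ for $|z|\le4r$ and to $0$ for $|z|\ge7r$, with $|\nabla v|\le C/r$. Let $\chi(z)=\chi_0(\log\|z\|_2/\log r)$, where $\chi_0$ is smooth, equal to $1$ on $(-\infty,1/4]$ and to $0$ on $[1/2,\infty)$. Put
$$H(z,w)=(v(z)-v(w))\,\chi(z-w).$$
The mixed derivative $\nabla_z\nabla_wH$ vanishes unless $r^{1/4}\le\|z-w\|_2\le r^{1/2}$. Each of its terms contains a derivative of $\chi$, so
\begin{equation}\label{mixed}
|\nabla_z\nabla_wH|\le\frac{C}{r\,|z-w|\log r}.
\end{equation}

On $\Omega$, the functions $H(z,\pi\,\cdot)$ are admissible, and we define
$$
U(i)=v(\pi x_i)-\Phi\big(H(\pi x_i,\pi\,\cdot)\big).
$$
Then $U=1$ for $|x_i|\le3r$ and $U=0$ for $|x_i|\ge8r$. We set $U(b)=1$, and $U=0$ at $a$ and at the other poles. If $U(j)\ne U(i)$ for an edge $(i,j)$, then $\pi x_j\ne\pi x_i$, so $x_i$ is good.

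Fix an edge $(i,j)$ with $3r\le|x_i|\le8r$, and let
$$f=H(\pi x_j,\pi\,\cdot)-H(\pi x_i,\pi\,\cdot).$$
Near $x_i$ both cutoffs equal $1$, so there $f$ is the constant $v(\pi x_j)-v(\pi x_i)$. By linearity, $U(j)-U(i)=f_i-\Phi(f)$. On $\Omega$, \eqref{mixed} shows that $\Delta_x=0$ unless $1\le|x-x_i|\le r$, and that
$$
\Delta_x\le\frac{C\varrho_{x_i}\varrho_x}{r\,|x-x_i|\log r}.
$$
Recall that $\bar R_x$ involves only good sites when $\Delta_x\ne0$. Lemma~\ref{estimator} and H\"older's inequality therefore give
\begin{equation}\label{gradU}
\E_i\big[(U(j)-U(i))^2;\Omega\big]\le\sum_{1\le|x-x_i|\le r}\frac{C}{r^2|x-x_i|^2\log^2r}\le\frac{C}{r^2\log r}.
\end{equation}

We return to \eqref{flux}. By Proposition~\ref{loops}~(iii),
$$
y_{i,j}\,|h(j)-h(i^*)|\le\sqrt{y_i\D_i}\le C\psi_i\sqrt{R_{x_i}\D_i}.
$$
The factor $\psi_i$ changes $\P$ into $\P_i$. At most $Cr^2$ edges contribute, and each only when $x_i$ is good. By the Cauchy--Schwarz inequality and \eqref{gradU},
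$$
\E[J;\Omega]\le C\Big(\sum_i\E_i\big[\D_iR_{x_i}e^{-\varepsilon R_{x_i}}\big]\Big)^{1/2}\Big(\frac1{\log r}\Big)^{1/2}.
$$
Since $Re^{-\varepsilon R}\le CR^{-15}$, Lemma~\ref{move} and \eqref{sumD} bound the sum by $C\,\E[J]$. With \eqref{Oc}, this gives
$$\E[J]\le C\big(\E[J]/\log r\big)^{1/2}+C/r.$$
As $\E[J]$ is finite by \eqref{second}, we conclude that $\E[J]\le C/\log r$.\qed

\section{Appendix}
\subsection{Subdivision of the edges}\label{s:sub}
Replace each edge $e=(i,j)$ by two edges $(i,m_e)$ and $(m_e,j)$ of weight $\al_e$, and put $m_e^*=m_{e^*}$. Place $m_e$ and $m_{e^*}$ at a common site, chosen among $x_i$ and $x_j$. The new graph has no loops and no edge fixed by $\star$. It satisfies \eqref{div}, and (H1)--(H3) with a larger $\ell$. Its $\star$-ERRW, observed at even times, is the original one. A flow on it satisfies $y_{i,m_e}=y_{m_e,j}$, and so defines a flow on $\G$ with the same $y_i$. Hence it suffices to prove Theorem~\ref{main} for the new graph.

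\subsection{A counting bound}
Two sites are called adjacent if they are at supremum distance $1$. The following estimate is standard.

\begin{lemma}\label{peierls}
Consider events indexed by $\Z^2$, each of probability at most $p$. Suppose that they are independent whenever their indices are pairwise at distance greater than $d$. The probability that some connected set of at most $n$ sites, containing a given site, carries at least $m$ occurring events is at most $C_0^{\,n}p^{m/(2d+1)^2}$, where $C_0$ is universal.
\end{lemma}
\begin{proof}
There are at most $C_0^{\,n}$ choices of such a connected set together with a subset of it. Any $m$ sites include at least $m/(2d+1)^2$ that are pairwise at distance greater than $d$.
\end{proof}

\footnotesize
\begin{thebibliography}{99}
\bibitem{ACK} O. Angel, N. Crawford and G. Kozma. Localization for linearly edge reinforced random walks. \emph{Duke Math. J.} 163 (2014).
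\bibitem{Bac} S. Bacallado. Bayesian analysis of variable-order, reversible Markov chains. \emph{Ann. Statist.} 39 (2011).
\bibitem{BST} S. Bacallado, C. Sabot and P. Tarr\`es. The $\star$-Edge-Reinforced Random Walk. arXiv preprint (2021).
\bibitem{DSZ} M. Disertori, T. Spencer and M. R. Zirnbauer. Quasi-diffusion in a 3D supersymmetric hyperbolic sigma model. \emph{Comm. Math. Phys.} 300 (2010).
\bibitem{FS} J. Fr\"ohlich and T. Spencer. Absence of diffusion in the Anderson tight binding model for large disorder or low energy. \emph{Comm. Math. Phys.} 88 (1983).
\bibitem{Her} J. Hermon. Reversibility of the non-backtracking random walk. arXiv:1707.01601.
\bibitem{Li} R. Li. A short proof of exponential decay in two-dimensional $O(N)$ models. arXiv:2612.44513.
\bibitem{MR} F. Merkl and S. W. W. Rolles. Bounding a random environment for two-dimensional edge-reinforced random walk. \emph{Electron. J. Probab.} 13 (2008).
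\bibitem{OAI} OpenAI. Exponential decay in two-dimensional classical $O(n)$ models. Preprint (2026), github.com/openai/math.
\bibitem{Osh} M. Oshikawa. Faster-than-power-law decay of order parameter correlations in the two-dimensional $\mathbb{RP}^2$ model: a rigorous result by vibe-proving. arXiv:2610.41256.
\bibitem{Pou} R. Poudevigne. Monotonicity and phase transition for the VRJP and the ERRW. arXiv:1911.02181.
\bibitem{ST15} C. Sabot and P. Tarr\`es. Edge-reinforced random walk, vertex-reinforced jump process and the supersymmetric hyperbolic sigma model. \emph{J. Eur. Math. Soc.} 17 (2015).
\bibitem{ST} C. Sabot and P. Tarr\`es. The $\star$-Vertex-Reinforced Jump Process. arXiv:2102.08988.
\bibitem{STZ} C. Sabot, P. Tarr\`es and X. Zeng. The vertex reinforced jump process and a random Schr\"odinger operator on finite graphs. \emph{Ann. Probab.} 45 (2017).
\bibitem{STo} C. Sabot and L. Tournier. Random walks in Dirichlet environment: an overview. \emph{Ann. Fac. Sci. Toulouse Math.} 26 (2017).
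\bibitem{SZ} C. Sabot and X. Zeng. A random Schr\"odinger operator associated with the vertex reinforced jump process on infinite graphs. \emph{J. Amer. Math. Soc.} 32 (2019).
\end{thebibliography}
\end{document}
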